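# Witten's twisted $A_\infty$-structures without transversality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Witten deformation turns the wedge product into an $A_\infty$-structure on Morse complexes, depending on a large parameter. Fukaya conjectured, and Chan, Leung and Ma proved, that it converges to the count of gradient trees when these are cut out transversally. We prove that it converges with no transversality at all, provided that the gradient fields are analytic and linearizable at their zeros. The limit is a virtual count, obtained by integrating Mathai–Quillen forms over normal cones of the spaces of gradient trees. This gives a canonical unital cyclic Morse $A_\infty$-category. For a single Morse function it gives a canonical commutative $A_\infty$-structure on the Morse complex, which is a model of the real homotopy type.

## 1. Introduction

Let $M$ be a closed oriented Riemannian manifold. If $M$ is simply connected, its de Rham algebra encodes its real homotopy type [Su]. Hodge theory transfers this information to an $A_\infty$-structure on harmonic forms [KS]. Witten [Wi] found another finite dimensional reduction by deforming the differential to
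$$d_f=e^{-\lambda f}\,d\,e^{\lambda f}.$$
For a Morse function $f$ and large $\lambda$, the low eigenforms of $\Delta_f=d_fd_f^*+d_f^*d_f$ span a complex with one generator for each critical point.

Fukaya [Fu] asked what happens to the wedge product under this deformation. Given functions $f_0,\dots,f_k$, homological perturbation defines products $m_k(\lambda)$ on the small eigenspaces of the differences $f_j-f_i$. His conjecture about them is now a theorem.

**Theorem (Chan–Leung–Ma [CLM]).** *If the spaces of gradient trees of $f_0,\dots,f_k$ are cut out transversally, then $m_k(\lambda)$ converges to the signed count of these trees as $\lambda\to\infty$.*

Transversality fails in the situations that are needed for the algebra. A category requires sequences with repeated objects, so the theorem above yields only a pre-category. A model of the homotopy type requires products on the Morse complex of one function, and then all edges of a tree follow the same vector field. Symmetric functions often violate even Smale's condition. The usual remedy is to choose a coherent system of perturbations, as in [Ab], and the resulting operations depend on that choice.

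The operations $m_k(\lambda)$ exist in all these situations and involve no such choice. We show that they still have a limit. Call a Morse function *tame* if its gradient is real analytic, and analytically linearizable at each zero. For analytic functions this holds for a dense set of metrics.

**Main Theorem.** *Suppose that each difference $f_j-f_i$ is constant or a tame Morse function. Then $m_k(\lambda)$ converges for every $k\ge1$, and the limit is a virtual count of gradient trees. The same holds for the products on the Witten complex of a single tame Morse function.*

Theorem 3 gives the precise statement. The spaces of trees may be singular, may have any dimension, and may contain broken trees. The limits need not be integers. They form a unital cyclic $A_\infty$-category and, for a single function, a $C_\infty$-algebra quasi-isomorphic to the de Rham algebra (Corollary 4). Thus Witten's deformation of one Morse function converges at the level of the real homotopy type.

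For $k=1$, convergence under Smale's condition is due to Helffer and Sjöstrand [HS2]. Dang and Rivière [DR] gave a dynamical proof for $k\le2$, and Ma [Ma] treated circle-equivariant products. Both works assume transversality. Le Peutrec, Nier and Viterbo [LNV] allow very degenerate functions, and determine the exponential size of the small eigenvalues. To our knowledge the Main Theorem is new even for $k=1$.

The method of [CLM] is a stationary phase computation at each tree, and it needs the trees to be isolated and nondegenerate. We proceed differently.

1. We express the Green operator and the spectral projection through the heat operator at times of order $\log\lambda$.
2. We cut each heat kernel at a fixed number of levels of the Morse function. Each piece is, to leading order, a Gaussian form in $\sqrt\lambda\,\sigma$, where $\sigma=0$ is the equation of a flow segment. This description is uniform from time zero to time $C\log\lambda$.
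3. A structure constant thereby becomes the integral of a fixed form over the graph of $\sqrt\lambda\,\sigma$. By o-minimality these graphs have locally bounded volume and converge.

Several ingredients are borrowed. The Gaussian forms are those of Mathai and Quillen [MQ], and their limits along singular sections were studied by Harvey and Lawson [HL]. Limits of graphs are MacPherson's construction of the normal cone [Ful], which underlies virtual classes [BF]. Our rescaling is in the spirit of Getzler's [Ge], and the link between Witten's heat kernel and Thom forms goes back to Bismut [Bi]. The logarithmic weight in §4.1 comes from [HS1].

Section 2 contains the setting. Section 3 proves the theorem from two analytic statements, which are established in Section 4.

## 2. Setting

### 2.1. Gradient trees

We fix a real analytic structure on $M$ and put $n=\dim M$. For a Morse function $f$, write $V=\nabla f$, and let $\varphi_t$ be the flow of $V$. The index of a critical point $q$ is $\dim W^s(q)$. We orient each $W^s(q)$.

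**Definition 1.** A Morse function is *tame* if $V$ is analytic and each critical point has an analytic chart in which $V$ is linear.

The function and the metric themselves need only be smooth. If both are analytic, then $f$ is tame whenever the Hessian eigenvalues at each critical point are Diophantine, by Siegel's theorem [Si]. For finitely many analytic Morse functions, this holds for almost every metric in any finite dimensional affine family of analytic metrics whose values at the critical points vary freely. Moment maps of circle actions with isolated fixed points on Kähler manifolds are also tame.

Write $z'\preceq z$ if a possibly broken or constant trajectory of $V$ runs from $z'$ to $z$. This relation is a closed partial order.

Let $\Gamma$ be a trivalent planar rooted tree with $k\ge2$ leaves. Attach a Morse function to each edge, and critical points $q_1,\dots,q_k$ and $q_0$ to the leaves and the root. All conditions on an edge refer to the function of that edge.

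**Definition 2.** A *generalized gradient tree* consists of a point $z_v\in M$ for each vertex and a length $t_e\in[0,\infty]$ for each internal edge, with the following properties.

- For an internal edge from $v$ to $v'$, we have $z_{v'}=\varphi_{t_e}(z_v)$ if $t_e<\infty$. If $t_e=\infty$, then $z_v\preceq q\preceq z_{v'}$ for some critical point $q$.
- We have $q_i\preceq z_v$ at the $i$-th leaf, and $z_v\preceq q_0$ at the root.

The tree is *interior* if all $t_e\in(0,\infty)$, $z_v\in W^u(q_i)$ at the leaves, and $z_v\in W^s(q_0)$ at the root.

The generalized gradient trees form a compact space $\overline{\mathcal M}(\Gamma,\vec q)$. The interior ones form the intersection of cooriented submanifolds $Z_e$, one for each edge, in
$$X=M^{k-1}\times(0,\infty)^{k-2}.$$
Suppose that all trees are interior and that $\operatorname{ind}q_0=\sum_i\operatorname{ind}q_i+2-k$. Then the homological intersection number of the $Z_e$ is defined. It is the signed count of trees if the intersection is transverse, and the Euler number of the obstruction bundle if it is clean.

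### 2.2. Witten's twisted de Rham category

Put $\epsilon=1/(2\lambda)$. Multiplication by $e^{\lambda f}$ conjugates $d_f$, $\epsilon d_f^*$ and $\epsilon\Delta_f$ to
$$d,\qquad Q=\epsilon d^*+\iota_V,\qquad P=dQ+Qd=\epsilon\Delta+L_V .$$
We always work with these conjugated operators.

Let $f$ be Morse, with $r$ critical points. For small $\epsilon$, exactly $r$ eigenvalues of $P$ are $O(e^{-c/\epsilon})$, and the others are at least $2c_0$, where $c,c_0>0$ are constants [HS2]. This does not require Smale's condition. Let $\Pi$ be the spectral projection onto the small eigenvalues, and put
$$H=QP^{-1}(1-\Pi),\qquad\text{so that}\qquad dH+Hd=1-\Pi .$$

Let $CM_f$ be the graded real vector space with basis $e_q$, indexed by the critical points. Suppose that the negative Hessian eigenvalues at $q$ are $-a_1,\dots,-a_j$, and that $E_1,\dots,E_j$ is an oriented orthonormal basis of $T_qW^s(q)$. Define
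$$\operatorname{ev}_q(\alpha)=\prod_{i=1}^j\Big(\frac{2\pi\epsilon}{a_i}\Big)^{1/2}\alpha_q(E_1,\dots,E_j),\qquad 
\Phi(\alpha)=\sum_q\operatorname{ev}_q(\alpha)\,e_q .$$
We will see that $\Phi:\operatorname{im}\Pi\to CM_f$ is invertible, and we write $\phi=\Phi^{-1}$. We use evaluation because integration over $W^s(q)$ is not known to be well behaved without Smale's condition. Under that condition the two identifications agree asymptotically, by the decay and WKB estimates in [CLM, §3.1].

If $f$ is constant, let $\Pi$ be the harmonic projection and $H=d^*\Delta^{-1}(1-\Pi)$. Let $CM_f$ be the space of harmonic forms and $\Phi$ the identity.

Now take a set of objects, and a function $h_{ij}$ for each ordered pair of objects. There are two main examples:

- **(A)** the objects are functions $f_i$, and $h_{ij}=f_j-f_i$;
- **(B)** there is one object, and $h_{00}=f$.

Consider the dg category in which every morphism complex is $(\Omega^*(M),d)$ and composition is the wedge product. In case (A), conjugation identifies it with the twisted de Rham category of [Fu, CLM]. Homological perturbation [KS] transfers its structure to the spaces $CM_{h_{ij}}$:
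$$m_1(\lambda)=\Phi\,d\,\phi,\qquad m_k(\lambda)=\sum_\Gamma\pm\, m_k^\Gamma(\lambda)\quad(k\ge2).$$
The operation $m_k^\Gamma(\lambda)$ has $\phi$ on the leaves, $\wedge$ at the vertices, $H$ on the internal edges and $\Phi\Pi$ on the root. Each edge uses the function $h_{ij}$ determined by the two objects that it separates.

**Theorem 3 (Main Theorem).** *Suppose that each $h_{ij}$ is constant or a tame Morse function.*

1. *Each map $\Phi$ is invertible for large $\lambda$. The operations $m_1(\lambda)$ and $m_k^\Gamma(\lambda)$ converge as $\lambda\to\infty$. Hence the limits $m_k$ satisfy the $A_\infty$ relations.*
2. *The limits are given by the normal cone integrals (3.4), through (3.5). If the functions on $\Gamma$ are Morse, these cones lie over generalized gradient trees. In particular, a coefficient of $m_k^\Gamma$ vanishes if $\overline{\mathcal M}(\Gamma,\vec q)$ is empty.*
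3. *If all points of $\overline{\mathcal M}(\Gamma,\vec q)$ are interior, the coefficient of $m_k^\Gamma$ is the homological intersection number, up to the overall sign fixed by orientation conventions.*

**Corollary 4.** *The limit is quasi-isomorphic to the de Rham dg category. It is invariant under the isometries of $M$ that preserve the functions $h_{ij}$.*

*In case (A) it is a strictly unital $A_\infty$-category, cyclic with respect to a nondegenerate pairing.*

*In case (B) it is a unital $C_\infty$-algebra on $CM_f$, quasi-isomorphic to $\Omega^*(M)$ as a commutative algebra. So it determines the real homotopy type when $M$ is simply connected.*

**Remark.** Take case (B) on a circle with at least two minima, and let $a$ be a minimum. The unit is the sum of the generators of all the minima, so part 2 gives $m_2(e_a,e_a)=e_a$. Commutativity and the Leibniz rule then give
$$m_2(e_a,m_1e_a)=\tfrac12\,m_1e_a .$$
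The nonzero coefficients of $m_1e_a$ are $\pm1$. So the limit is not integral, and it cannot be the count of trees for any single perturbation.

## 3. Proof of Main Theorem

### 3.1. Results for a single Morse function

Fix a tame Morse function $f$. Put
$$K_t=e^{-tP},\qquad \mathcal K=K_t-dt\,QK_t .$$
We identify an operator with its kernel, a form in $(z,z')\in M\times M$, where $z'$ is the source and $z$ the target. With the Koszul rule, composition corresponds, up to an overall sign, to multiplying kernels and integrating over the intermediate point. The kernel $\mathcal K$ is a closed $n$-form on $(0,\infty)\times M\times M$.

**Lemma 5.** *For every $N$ there is $C_0$ such that, with $T=C_0|\log\epsilon|$,*
$$\Pi=\sum_{j=1}^r(-1)^{j-1}\binom rjK_{jT}+O(\epsilon^N),\qquad 
H=\Big(\int_0^TQK_t\,dt\Big)(1-\Pi)+O(\epsilon^N).$$
*The errors are measured in $C^N(M\times M)$.*

This is proved in §4.1. From now on $N\ge2$ is arbitrary, and $0<t\le rT$.

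Cover $M$ by finitely many analytic charts, each extending past its closure, in which
$$V=-Ax\cdot\partial_x+By\cdot\partial_y,\qquad A,B\text{ positive and diagonal}.$$
At a critical point, take a product of two balls, with coordinates orthonormal at the origin. At a regular point, the flow box theorem lets us take $V=y\cdot\partial_y$ on a ball away from the origin, with no $x$ variables. In both cases, a trajectory of the linear field with both ends in the chart stays in the chart.

Let $\mu$ be the least diagonal entry of all the matrices $A,B$. For $z=(x,y)$ and $z'=(x',y')$ in one chart, put
$$\sigma=(x-e^{-tA}x',\ e^{-tB}y-y'),\qquad \beta=1-e^{-\mu t/2},\qquad \tau=\beta^{1/4},\qquad w=\frac{\sigma}{\sqrt{\epsilon\beta}}. \tag{3.1}$$
The map $\sigma$ extends continuously to $t\in[0,\infty]$. For finite $t$, the equation $\sigma=0$ says that $z=\varphi_t(z')$. For $t=\infty$, it says that $z'$ and $z$ lie on the stable and unstable manifolds of the critical point of the chart.

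We use three kinds of forms in $(t,z,z')$.

- A *principal* form is the pullback of a form $\Theta(z,z',\tau,w)$ that does not depend on $\epsilon$ and is compactly supported in a chart in $z$ and $z'$. Its coefficients and their derivatives in $(z,z',w)$ are continuous for $\tau\in[0,1]$, and decrease rapidly in $w$, uniformly in the other variables.
- A *subprincipal* form is the pullback of a form $\Theta_\epsilon(z,z',\sqrt t,w)$ with the same support. The corresponding seminorms of its coefficients are $O(\epsilon^{1/2}|\log\epsilon|^C)$.
- A *remainder* is $O(\epsilon^N)$, together with its derivatives in $(z,z')$ of order at most $N$.

In the first two cases, $dw$ is a member of the coframe in which coefficients are measured. This is essential, because its pullback is large.

**Proposition 6.** *There is $\delta>0$ such that the following statements hold in the region $f(z)\le f(z')+3\delta$.*

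1. *The form $\mathcal K$ is a finite sum of principal forms, subprincipal forms and remainders.*
2. *Its principal part is $\sum\rho(z)\theta(z')\,\mathcal U$. Here the $\theta$ form a partition of unity, $\rho=1$ near $\operatorname{supp}\theta$, and $\mathcal U$ is the Mathai–Quillen form (4.5). The coefficient of $dw_1\cdots dw_n$ in $\mathcal U$ is, up to sign, a Gaussian probability density. At $t=\infty$, $x'=y=0$, in the chart of a critical point, its covariance is $\operatorname{diag}(A^{-1},B^{-1})$.*
3. *For a smooth vector field $Y$ acting on $z$, the forms $dt\wedge\epsilon L_YK_t$ and $dt\wedge\epsilon\iota_YK_t$ are sums of subprincipal forms and remainders.*

*For a constant function, $H$ is the sum of a continuous kernel and the integral over $0<t<1$ of principal forms with $w=(z-z')/\sqrt\beta$.*

This is proved in §§4.2–4.5. Without Smale's condition, a long trajectory cannot be described by one regular equation. We therefore keep the intermediate points as variables.

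**Lemma 7.** *The form $\mathcal K$ is a sum of a fixed finite number of chains*
$$\int\omega_l(t_l,z,z_{l-1})\wedge\dots\wedge\omega_1(t_1,z_1,z').$$
*The integral is over $z_1,\dots,z_{l-1}$ and over $t_1+\dots+t_l=t$. Each $\omega_i$ is principal, subprincipal or a remainder. The points $z_i$ range over a compact set containing no critical point.*

*Proof.* For a function $\chi$, we have
$$[Q,\chi]=-\epsilon\iota_{\nabla\chi},\qquad [P,\chi]=\{Q,d\chi\}-\epsilon L_{\nabla\chi},\qquad [\chi,K_t]=\int_0^tK_{t-s}[P,\chi]K_s\,ds .$$
Since $Q^2=0$ and $Q$ commutes with $K_t$, it follows that
$$[\chi,\mathcal K]=\mathcal K*(d\chi\,\mathcal K)-\mathcal K*(ds\,\epsilon L_{\nabla\chi}K_s)-dt\,\epsilon\iota_{\nabla\chi}K_t . \tag{3.2}$$
Here $*$ means composing at times $t-s$ and $s$, and integrating over $s$. Indeed, the part of $\mathcal K(t-s)\,d\chi\,\mathcal K(s)$ containing $ds$ is
$$ds\wedge(1-dt\,Q)K_{t-s}\{Q,d\chi\}K_s .$$

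Put $c_j=j\delta$. Choose a function $\chi_j$ of $f$ which is $0$ for $f\le c_j$ and $1$ for $f\ge c_{j+1}$, and whose differential vanishes near the critical levels.

By a partition of unity, we may restrict the source to $c_{j-2}\le f\le c_j$. Then
$$\mathcal K=(1-\chi_j)\mathcal K+[\chi_j,\mathcal K].$$
Proposition 6 applies to the first summand. It also applies to the last term of (3.2), and to the right hand factors of the two convolutions. Their left hand factors have source in $\operatorname{supp}d\chi_j$, so we repeat the argument for them with $j+1$. The process stops when $c_j>\max f$. ∎

**Lemma 8.** *The kernel $\Pi$ is $O(\epsilon^\infty)$ on compact subsets of $\{z'\not\preceq z\}$. The kernel $\mathcal K$ is $O(\epsilon^\infty)$ on compact subsets of $\{0<t<\infty,\ z\ne\varphi_t(z')\}$. The same holds for their derivatives.*

*Proof.* Apply Lemmas 5 and 7. By compactness there is $c>0$ such that, at each point of the domain of integration of a chain, some factor is a remainder or has $|\sigma|\ge c$. That factor is $O(\epsilon^N)$.

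Every other factor has $L^1$ norm at most $\epsilon^{-C}$ in its time variable and either one of its two points. The exponent $C$ does not depend on $N$, which is arbitrary. For derivatives, interpolate with the polynomial bounds of §4.1. ∎

### 3.2. Limits of graphs

We call a set *definable* if it is definable in the structure $\mathbb R_{\mathrm{an},\exp}$, which is o-minimal [DMM]. This structure contains analytic maps restricted to compact semianalytic sets, as well as $\exp$ and $\log$. We use two standard properties [vdD].

- In a definable family of sets, the discrete members are finite and have bounded cardinality.
- A definable family of finite sets, indexed by small $\epsilon>0$, is a finite union of definable curves. Every definable real function along such a curve is eventually monotone.

The next lemma is an elementary form of the convergence of definable chains.

**Lemma 9.** *Let $F_\epsilon:Y_\epsilon\to\mathbb R^D$ be a definable family of $C^1$ maps from definably oriented $d$-manifolds.*

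1. *For each coordinate $d$-form $d\zeta_I$, the integrals $\int_{Y_\epsilon}(1+|F_\epsilon|)^{-d-1}|F_\epsilon^*d\zeta_I|$ are bounded.*
2. *The currents $(F_\epsilon)_*[Y_\epsilon]$ converge to a current $C$ as $\epsilon\to0$. Moreover $\int F_\epsilon^*\Theta\to\langle C,\Theta\rangle$ for every continuous form $\Theta$ of size $O((1+|\zeta|)^{-d-1})$.*

*Proof.* Let $F_{\epsilon,I}$ consist of the components of $F_\epsilon$ indexed by $I$. For $a\in\mathbb R^d$, let $R_\epsilon(a)$ be the set of regular points of $F_{\epsilon,I}$ with image $a$. These sets are discrete and form a definable family, so they have bounded cardinality. The area formula gives part 1. It also gives
$$\int F_\epsilon^*(h\,d\zeta_I)=\int_{\mathbb R^d}\ \sum_{y\in R_\epsilon(a)}\operatorname{sign}\det DF_{\epsilon,I}(y)\ h(F_\epsilon(y))\,da .$$
Fix $a$. For small $\epsilon$, the points of $R_\epsilon(a)$ move on finitely many definable curves. Along each curve the sign is eventually constant, and $F_\epsilon$ either converges or tends to infinity. So the integrand converges for every $a$. It is bounded by a constant times $(1+|a|)^{-d-1}$, and part 2 follows by dominated convergence. ∎

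### 3.3. Convergence of tree integrals

Let $\operatorname{ev}_q^-$ be the evaluation associated with $-f$. Put
$$v_q=(\mathrm{id}\otimes\operatorname{ev}_q^-)\Pi\in\operatorname{im}\Pi,\qquad N_{pq}=\operatorname{ev}_p(v_q).$$

A *tree integral* is a number obtained in the following way. Start with fixed smooth forms and forms $v_q$. Apply wedge products and operators $H$ and $\Pi$ finitely many times, for any constant or tame Morse functions. Finally, apply some $\operatorname{ev}_p\Pi$ or integrate over $M$. We also count $N_{pq}$ and $\operatorname{ev}_p(dv_q)$ as tree integrals.

**Proposition 10.** *Every tree integral converges as $\epsilon\to0$.*

*Proof.* Write every operator as a kernel, and substitute Lemmas 5 and 7. For constant functions use the last statement of Proposition 6. We obtain a fixed finite number of integrals. The integrand of each is a product of principal forms, subprincipal forms, remainders and fixed continuous forms.

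We first deal with the evaluations at critical points. These act on the first or last factor of a chain for $\Pi$. If that factor is not a remainder, it vanishes unless its chart is that of the critical point. By Cartan's formula for $d$, the evaluations are built from contractions and Lie derivatives along $\sqrt\epsilon\,\partial_x$ and $\sqrt\epsilon\,\partial_{y'}$. By (3.1), these vector fields act as $\pm\beta^{-1/2}\partial_w$, up to terms of order $\sqrt\epsilon$.

The factor $\beta^{-1/2}$ is harmless. If the chain has one factor, its time is at least $T$. Otherwise the other end of the evaluated factor stays away from the critical points. Then $|\sigma|\ge c$ for $t\le1$, and small times contribute a remainder. So evaluation preserves the three kinds of forms.

Let $Y_\epsilon$ be the domain of one of our integrals. Its points consist of finitely many points of $M$, confined to charts where necessary, and of times in simplices $\sum t_i<T$ or $\sum t_i=jT$, or in $(0,1)$. Embed $M$ analytically in a Euclidean space, and define
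$$F_\epsilon=\big(\text{all points},\ \text{all }\tau_i,\ \text{all }\sqrt{t_i/T},\ \text{all }w_i\big). \tag{3.3}$$
Here $w_i$ is included only for the principal and subprincipal factors. The family $F_\epsilon$ is definable, because the charts are analytic and $T=C_0|\log\epsilon|$. The cutoffs and the metric do not enter $F_\epsilon$. Only the coordinates $w_i$ are unbounded.

Suppose that some factor is subprincipal or a remainder. Then the integrand is a combination of the forms $F_\epsilon^*d\zeta_I$, with coefficients bounded by
$$C\epsilon^{1/2}|\log\epsilon|^C(1+|F_\epsilon|)^{-d-1}.$$
The integral tends to zero by Lemma 9(1).

Otherwise the integrand is $F_\epsilon^*\Theta$ for a fixed continuous form $\Theta$ that decreases rapidly, and Lemma 9(2) applies. Lemma 9(1) also shows that all these integrals converge absolutely, which justifies the substitutions. ∎

The proof gives a formula. The limit of a tree integral is a finite sum
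$$\sum_\alpha c_\alpha\,\langle C_\alpha,\Theta_\alpha\rangle,\qquad c_\alpha\in\mathbb Z. \tag{3.4}$$
The current $C_\alpha$ is the limit of the graphs of $\sigma/\sqrt{\epsilon\beta}$, where $\sigma$ now collects the equations of all the flow segments. We call it the *normal cone* of these equations. When all the functions are Morse, $\Theta_\alpha$ is a product of cutoffs, their differentials and Mathai–Quillen forms, contracted at the critical points.

On the support of $C_\alpha$, every $\sigma$ belonging to a Morse function vanishes. In a chain for $\Pi$, at least one time is infinite there. So the segments fit together into a generalized gradient tree.

### 3.4. Proof of parts 1 and 2

By Lemma 8, $N_{pq}=O(\epsilon^\infty)$ unless $q\preceq p$. Only chains with one factor contribute to the limit of $N_{qq}$, since a trajectory from $q$ to $q$ is constant. Proposition 6(2) and the normalization of $\operatorname{ev}_q$ then give $N_{qq}\to\pm1$. Here we use that the coefficients in Lemma 5 add up to $1$.

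So the matrix $(N_{pq})$ converges to an invertible matrix that is triangular with respect to $\preceq$. Since $\operatorname{im}\Pi$ has dimension $r$, the map $\Phi$ is invertible for large $\lambda$, and
$$\phi(e_q)=\sum_pv_p\,(N^{-1})_{pq}. \tag{3.5}$$
The entries $(N^{-1})_{pq}$ converge, and they are $O(\epsilon^\infty)$ unless $q\preceq p$.

Every coefficient of $m_1(\lambda)$ or $m_k^\Gamma(\lambda)$ is therefore a combination of tree integrals with convergent coefficients. Proposition 10 proves part 1. Part 2 follows from (3.4), (3.5) and the transitivity of $\preceq$. ∎

### 3.5. Proof of part 3

Choose $\kappa\in C_c^\infty(X)$, supported close to $\overline{\mathcal M}(\Gamma,\vec q)$ and equal to $1$ near it. By the description of the supports of the cones, the coefficient of $m_k^\Gamma$ is
$$\pm\lim\int_X\kappa\bigwedge_e\omega_e .$$
Here $\omega_e$ is $\mathcal K$ on an internal edge and $\phi(e_{q_i})$ on a leaf. On the root it is the kernel of $\operatorname{ev}_{q_0}\Pi$, which is, up to sign, the form $v_{q_0}$ of the negative of the root function.

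We claim that, near $\operatorname{supp}\kappa$, each $\omega_e$ has the following properties. It is polynomially bounded in $1/\epsilon$, it is $O(\epsilon^\infty)$ away from $Z_e$, and it is closed up to $O(\epsilon^\infty)$. Its integral over a normal disc of $Z_e$ tends to $\pm1$.

For $\mathcal K$, this follows from Lemma 8 and from the fact that $K_t$ preserves integrals of top forms.

For a leaf, let $q$ be its critical point. The closed set of points $z$ with $q\prec p\preceq z$ for some critical point $p$ does not meet $W^u(q)$. By Lemma 8 and (3.5), near $W^u(q)$ the form $\phi(e_q)$ is therefore concentrated on $W^u(q)$, and it equals $\pm(1+o(1))v_q+O(\epsilon^\infty)$. For the same reason,
$$d\phi(e_q)=\phi(m_1(\lambda)e_q)=O(\epsilon^\infty)$$
there. By Stokes' theorem, the normal integral can be computed on a small stable disc at $q$. There it tends to $1$, by Proposition 6(2). The root is treated in the same way, which proves the claim.

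Let $\Upsilon_e$ be a fixed Thom form of $Z_e$, supported in a thin tube. The Poincaré lemma with compact vertical supports gives
$$\omega_e=\pm(1+o(1))\Upsilon_e+d\eta_e+O(\epsilon^\infty),$$
where $\eta_e$ is polynomially bounded and supported in the tube. For thin enough tubes, $d\kappa$ vanishes on their intersection. By Stokes' theorem the limit is $\pm\int\kappa\bigwedge_e\Upsilon_e$, which is the intersection number. ∎

### 3.6. Proof of Corollary 4

A limit of isomorphic $A_\infty$-structures can be more degenerate than they are, so the first assertion needs an argument.

Homological perturbation gives an $A_\infty$-functor from the de Rham category to the transferred one, with linear part $p_\lambda=\Phi\Pi$. Its components are finite sums of expressions in $\wedge$, $H$ and $\Pi$, followed by $\Phi\Pi$ [Mar]. On fixed smooth inputs they converge, by Proposition 10. So they define an $A_\infty$-functor to the limit.

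Let $\Pi_0$ and $H_0$ be the operators of a constant function. Put $j_\lambda=\Pi_0\phi$ and $s_\lambda=p_\lambda H_0\phi$. Then $j_\lambda p_\lambda=1$ on harmonic forms, and
$$1-p_\lambda j_\lambda=m_1(\lambda)s_\lambda+s_\lambda m_1(\lambda).$$
All these maps converge, again by Proposition 10. Hence $\lim p_\lambda$ is a quasi-isomorphism.

Invariance under isometries and strict unitality hold for each $\lambda$, and the unit does not depend on $\lambda$. So they hold in the limit.

In case (A), the operator $H$ of $f$ is, up to sign, the transpose of the operator $H$ of $-f$ under the pairing $\int\alpha\wedge\alpha'$. The same is true of $\Pi$. So the transferred structure is cyclic [Ka]. Expand the kernel $\Pi$ in the bases $\phi(e_q)$ of $f$ and $-f$. This shows that, up to signs, $(N_{pq})$ is the inverse of the matrix of the pairing. The limit pairing is therefore nondegenerate.

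In case (B), the transferred structure is a $C_\infty$-structure [CG], and this is a closed condition. In characteristic zero, commutative dg algebras that are quasi-isomorphic as associative algebras are quasi-isomorphic as commutative algebras [CPRW]. We apply this to $\Omega^*(M)$ and a commutative rectification of the limit. ∎

## 4. WKB for the heat operator

### 4.1. A priori estimate

We prove Lemma 5. The standard parabolic energy estimates give, uniformly in $\epsilon$,
$$\|K_t\|_{H^s\to H^s}\le Ce^{Ct},\qquad \|K_t\|_{H^s\to H^{s+m}}\le Ce^{Ct}\big(\epsilon\min(t,1)\big)^{-m/2}. \tag{4.1}$$
The main point is the following resolvent bound on unweighted $L^2$:
$$\|(P-\zeta)^{-1}\|\le\epsilon^{-C}\qquad\text{if }|\zeta|=c_0\text{ or }\operatorname{Re}\zeta=c_0 . \tag{4.2}$$

Let $\varrho(s)$ be the distance from $s$ to the set of critical values. Since $f$ is Morse, $|df|^2\ge c\varrho(f)$. For a large constant $R$, put
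$$\Psi=\psi(f),\qquad \psi'(s)=\Big(1-\frac{C_1R^2\epsilon}{\varrho(s)}\Big)_+,\qquad\psi(0)=0 .$$
Choose $C_1$ so that $\Psi$ is constant on the ball of radius $2R\sqrt\epsilon$ about each critical point. Let $\chi$ be a cutoff supported in these balls and equal to $1$ on the balls of radius $R\sqrt\epsilon$. Outside the smaller balls,
$$|df|^2-|d\Psi|^2\ge cR^2\epsilon .$$
Also $\lambda|\Psi-f|\le C_R|\log\epsilon|$.

The operator $\mathcal L=\epsilon\Delta_f=\epsilon\nabla^*\nabla+|df|^2/(4\epsilon)+O(1)$ is self-adjoint. Suppose that
$$(\mathcal L-\zeta)(e^{-\lambda\Psi}u)=e^{-\lambda\Psi}v .$$
Pair this equation with $e^{\lambda\Psi}u$ and take the real part. This gives
$$\epsilon\|\nabla u\|^2+cR^2\|(1-\chi)u\|^2\le C\|u\|^2+\|v\|^2 .$$
Since $\Psi$ is locally constant on $\operatorname{supp}\chi$, we have $(\mathcal L-\zeta)\chi u=\chi v+[\mathcal L,\chi]u$. The spectral gap gives
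$$\|\chi u\|\le C\|v\|+CR^{-1}\big(\sqrt\epsilon\,\|\nabla u\|+\|u\|\big).$$
The constants here do not depend on $R$. For large $R$ we conclude that $\|u\|\le C\|v\|$. Replacing $\Psi$ by $f$ costs a power of $\epsilon$, and (4.2) follows.

The numerical range of $P$ lies in $\{|\operatorname{Im}\zeta|\le\operatorname{Re}\zeta+C/\epsilon\}$. Integrate $e^{-t\zeta}(\zeta-P)^{-1}$ along a segment of the line $\operatorname{Re}\zeta=c_0$, continued by two rays outside that region. This gives
$$\|K_t(1-\Pi)\|\le\epsilon^{-C}e^{-c_0t}\qquad(t\ge1).$$
Split off a factor $K_1$ on each side and use (4.1). We get the same bound for the kernel in $C^N$, for $t\ge3$, with $C$ depending on $N$. Since $H=\int_0^\infty QK_t(1-\Pi)\,dt$, the formula for $H$ follows when $C_0$ is large.

For $\Pi$, it remains to show that $(1-K_T)^r\Pi$ is $O(\epsilon^\infty)$. Write
$$(1-e^{-T\zeta})^r=e^{-2\zeta}\zeta^rg(\zeta).$$
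The function $g$ is entire, and polynomially bounded in $1/\epsilon$ on the circle $|\zeta|=c_0$. On that circle,
$$\zeta^r=\prod_j(\zeta-\zeta_j)+O(e^{-c/\epsilon}),$$
where the $\zeta_j$ are the small eigenvalues. The product annihilates $\operatorname{im}\Pi$ when $P$ is substituted for $\zeta$. So (4.2) and the Cauchy integral give $P^rg(P)\Pi=O(\epsilon^\infty)$ on $L^2$. Composing with $K_1$ on both sides gives the bound for the kernel. ∎

### 4.2. The local model

Embed $M$ isometrically in a Euclidean space, and let $X_a$ be the gradients of the coordinate functions. These vector fields satisfy (see [ELL])
$$\sum_aX_a\otimes X_a=g^{-1},\qquad\sum_aX_a\otimes\nabla X_a=0,\qquad\text{and hence}\qquad d^*=-\sum_a\iota_{X_a}L_{X_a}.$$

Fix a chart. Extend $V$ linearly to $\mathbb R^n$. Extend the $X_a$ to fields with bounded derivatives of all orders. After adding fields that vanish on the chart, we may assume that they span uniformly.

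Use the coordinates $t$, $b=(x',y)$ and $u=(u_1,u_2)=\sigma/\sqrt\epsilon$, so that $w=u/\sqrt\beta$. Let vector fields on $\mathbb R^n$ act on the target. Then
$$D:=\partial_t+V\quad\text{becomes}\quad\partial_t+W,\qquad W=By\cdot\partial_y-Au_1\cdot\partial_{u_1},$$
and $\sqrt\epsilon X_a$ becomes
$$Y_a=X_a^x\cdot\partial_{u_1}+e^{-tB}X_a^y\cdot\partial_{u_2}+\sqrt\epsilon\,X_a^y\cdot\partial_y .$$
Here $X_a$ is evaluated at $z=(e^{-tA}x'+\sqrt\epsilon u_1,\,y)$. On each time slice, the equations defining $K$ and $\mathcal K$ become
$$(\partial_t+L_W)K=\sum_aL_{Y_a}^2K,\qquad \iota_D\mathcal K=\sum_a\iota_{Y_a}L_{Y_a}K . \tag{4.3}$$
They contain no negative power of $\epsilon$. The initial value of $K$ is the delta form of $\{u=0\}$.

### 4.3. The leading term

For $0\le s\le t$, put
$$\gamma_s=(e^{-sA}x',\,e^{-(t-s)B}y),\qquad 
\xi_a(s,t,b)=\big(e^{-(t-s)A}X_a^x(\gamma_s),\ e^{-sB}X_a^y(\gamma_s)\big).$$
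At $\epsilon=0$, the field $Y_a$ becomes $Y_a^0=\xi_a(t,t,b)\cdot\partial_u$.

We take the Fourier transform in $u$ and $du$. Introduce odd variables $\pi_i$ and even variables $p_i=d\pi_i$, and write
$$\kappa=c_n\int e^{i\,d(\pi\cdot u)}\,\hat\kappa\ dp\,d\pi . \tag{4.4}$$
The integral in $\pi$ is a Berezin integral. The constant is chosen so that $\hat\kappa=1$ gives the initial delta form.

Under this transform, contraction with $\xi\cdot\partial_u$ becomes multiplication by $i\,\xi\cdot\pi$. The Lie derivative becomes multiplication by $i\,d(\xi\cdot\pi)$. The transform is covariant under linear changes of $u$ that depend on $(t,b)$, if $\pi$ is changed dually.

Define the closed form $\mathcal U$ by
$$\hat{\mathcal U}=e^{-d\Xi},\qquad \Xi=\sum_a\int_0^t(\xi_a\cdot\pi)\,d(\xi_a\cdot\pi)\,ds . \tag{4.5}$$
Here $d$ also differentiates in $t$.

This form solves (4.3) with $Y_a^0$ in place of $Y_a$. To see this, use the coordinates $(x',e^{-tB}y)$ and $(e^{tA}u_1,u_2)$. In them $D=\partial_t$, and $\xi_a$ does not depend on $t$. So $\iota_Dd\Xi$ is the integrand of $\Xi$ at $s=t$, which gives the second equation. Applying $d$ gives the first.

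We now check that $\mathcal U$, after cutting off, is principal. In the variable $w$, the form $\Xi$ is determined by
$$\mathsf C=\beta^{-1}\sum_a\int_0^t\xi_a\otimes\xi_a\,ds,\qquad 
\omega=\beta^{-1}\sum_a\int_0^t\xi_a\wedge d\xi_a\,ds .$$
Thus $\mathcal U$ is the Gaussian density in $w$ with covariance $2\mathsf C$, multiplied by a polynomial in $w,dw,\mathsf C^{-1},d\mathsf C,\omega,d\omega$. The matrix $\mathsf C$ is uniformly positive, because the $X_a$ span. Both $\mathsf C$ and $\omega$ are smooth up to $t=0$.

For large $t$ and bounded $b$, we have, with all derivatives,
$$\xi_a=\xi_a^-(s,x')+\xi_a^+(t-s,y)+O(e^{-\mu t}),$$
where
$$\xi_a^-=\big(0,\ e^{-sB}X_a^y(e^{-sA}x',0)\big),\qquad 
\xi_a^+(\ell,y)=\big(e^{-\ell A}X_a^x(0,e^{-\ell B}y),\ 0\big).$$
So $\beta\mathsf C$ and $\beta\omega$ differ by $O(te^{-\mu t})$, with all derivatives, from expressions whose coefficients do not depend on $t$. The coefficient of $dt$ in the limit of $\omega$ is
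$$\sum_a\int_0^\infty\xi_a^+\wedge\partial_\ell\xi_a^+\,d\ell .$$

This coefficient vanishes. In a regular chart, $\xi_a^+=0$. In a critical chart, $\xi_a^+$ is the $x$-component of $(\varphi_\ell)_*X_a$ at $(0,y)$, and
$$\sum_aX_a\wedge[V,X_a]=\sum_aX_a\wedge\nabla_VX_a-\sum_aX_a\wedge\nabla_{X_a}V=0 .$$
The last sum is zero because $V$ is a gradient.

It follows that the $dt$-components of $\mathcal U$, in the variables $(t,b,w)$, are $O(e^{-3\mu t/4})$. Since $dt=O(e^{\mu t/2})\,d\tau$, all coefficients of $\mathcal U$ are continuous for $\tau\in[0,1]$. At $t=\infty$ and $b=0$, in a critical chart, we find $2\mathsf C=\operatorname{diag}(A^{-1},B^{-1})$.

### 4.4. The WKB iteration

Let $\mathcal S$ be the space of $t$-dependent forms in $(b,w)\in\mathbb R^{2n}$ whose coefficients $h$ satisfy
$$|w^\alpha\partial_w^{\alpha'}\partial_b^{\alpha''}h|\le C(1+t)^C$$
for all multi-indices, with $C$ depending on them. Equivalently, the transform (4.4) satisfies the same bounds in the variables $(b,\sqrt\beta\,p,\sqrt\beta\,\pi)$.

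Let $U(t,s)$ be the propagator of $\partial_t+L_W-\sum_aL_{Y_a^0}^2$.

**Lemma 11.** *The operators $U(t,s)$ preserve the seminorm bounds of $\mathcal S$, uniformly for $0<s\le t$.*

*Proof.* On the Fourier side, $U(t,s)$ first pulls back by the contraction which multiplies $y$ by $e^{-(t-s)B}$ and multiplies $p_1,\pi_1$ by $e^{-(t-s)A}$. It then multiplies by
$$\exp\Big(-\sum_a\int_s^t\big(d(\xi_a(s',t,b)\cdot\pi)\big)^2\,ds'\Big),$$
where $d$ is taken at fixed $t$.

The coefficients of the exponent and all their $b$-derivatives are $O(\beta(t))$. Its part without odd variables is $-G(p)$, where
$$G(p)\ge c\int_s^t\big(|e^{-(t-s')A}p_1|^2+|e^{-s'B}p_2|^2\big)\,ds' .$$
Considering one coordinate at a time, we get
$$G(p)+\beta(s)\big(|e^{-(t-s)A}p_1|^2+|p_2|^2\big)\ge c\,\beta(t)|p|^2 .$$
So at each $p$, one of the two factors supplies rapid decay in $\sqrt{\beta(t)}\,p$. Derivatives cost only powers of this variable, because $\beta(s)\le\beta(t)$. ∎

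In the variables $(b,w)$, the field $\sqrt\beta\,Y_a$ depends on $\epsilon$ only through $\sqrt{\epsilon\beta}$. Taylor expansion therefore gives
$$\sum_aL_{Y_a}^2\sim\sum_{j\ge0}\epsilon^{j/2}\mathcal L_j,\qquad \mathcal L_j\,\mathcal S\subset\beta^{j/2-1}\mathcal S .$$
Let $K^{(0)}\in\mathcal S$ be the restriction of $\mathcal U$ to the time slices. Define
$$K_t^{(j)}=\int_0^tU(t,s)\sum_{i=1}^j\mathcal L_iK_s^{(j-i)}\,ds .$$
By Lemma 11 and induction, $K^{(j)}\in\beta^{j/2}\mathcal S$.

The sum $K^{[L]}=\sum_{j<L}\epsilon^{j/2}K^{(j)}$ has the correct initial value. By Taylor's formula,
$$(\partial_t+P)K^{[L]}\in\epsilon^{L/2}\beta^{L/2-1}\mathcal S, \tag{4.6}$$
uniformly in $\epsilon$. An element of $\mathcal S$ has $C^m$ norm at most $C(\epsilon\beta)^{-(n+m)/2}(1+t)^C$ in the variables $(z,z')$. So for large $L$, the error (4.6) is smaller than any prescribed power of $\epsilon$ in any prescribed $C^m$ norm, for $t\le rT$.

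### 4.5. WKB approximation

We finish the proof of Proposition 6. Choose $\eta>0$ and a partition of unity $\{\theta\}$ with the following property. For each $\theta$ there is a cutoff $\rho$, supported in a chart, which equals $1$ on the $2\eta$-neighbourhood of $\operatorname{supp}\theta$.

The inequality $|df|^2\ge c\varrho(f)$ shows that a trajectory along which $f$ increases by at most $6\delta$ has length $O(\sqrt\delta)$. Fix $\delta$ so that this length is less than $\eta$.

Let $z'\in\operatorname{supp}\theta$ and $z\in\operatorname{supp}d\rho$. If $|\sigma|$ is small, then $\gamma_s$ is a trajectory in the chart whose ends are close to $z'$ and $z$. It follows that $|\sigma|\ge c$ if $f(z)\le f(z')+5\delta$. We also have $|\sigma|\ge c$ if $t$ is small.

Put $\tilde K_t=\rho(z)K_t^{[L]}\theta(z')$. By (4.6) and the preceding paragraph,
$$(\partial_t+P)\tilde K_t=E_t'+E_t'' .$$
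Here $E'$ is smaller than any prescribed power of $\epsilon$ when $L$ is large. The term $E''$ is polynomially bounded, and is supported in $\{f(z)\ge f(z')+4\delta\}$. Duhamel's formula gives
$$K_t\theta-\tilde K_t=-\int_0^tK_{t-s}(E_s'+E_s'')\,ds .$$

By (4.1), $K_{t-s}$ costs only a fixed power of $\epsilon$ for $t\le rT$. So $E'$ contributes a remainder.

The operator $e^{-\lambda f}K_te^{\lambda f}=e^{-t\epsilon\Delta_f}$ is a contraction on $L^2$. So the contribution of $E''$ is exponentially small in $L^2$ on $\{f(z)\le f(z')+\tfrac72\delta\}$, and the same holds for its derivatives in $z'$. By interpolation with (4.1), it is a remainder on $\{f(z)\le f(z')+3\delta\}$.

It remains to identify the terms of $\tilde K$. On the time slices, $K^{[L]}-K^{(0)}\in\sqrt{\epsilon\beta}\,\mathcal S$. In the coordinates $(t,b,w)$, the second equation of (4.3) reads
$$\iota_{\partial_t}\mathcal K=\sum_a\iota_{Y_a}L_{Y_a}K-\iota_{W'}K,\qquad 
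W'=By\cdot\partial_y-Aw_1\cdot\partial_{w_1}-\frac{\beta'}{2\beta}\,w\cdot\partial_w .$$
The form $\mathcal U$ satisfies the same equation with $Y_a^0$. So, for bounded $b$ and up to a remainder, the $dt$-components of $\mathcal K$ and $\mathcal U$ differ by an element of $\sqrt{\epsilon/\beta}\,\mathcal S$. Since
$$\beta^{-1/2}dt=O(\sqrt{1+t})\,d\sqrt t,$$
this difference is subprincipal. Together with §4.3, this proves parts 1 and 2.

For a smooth field $Y$ on the chart, $\sqrt{\epsilon\beta}\,Y$ has bounded coefficients and derivatives in the variables $(b,w)$. So $\epsilon L_Y$ and $\epsilon\iota_Y$ map $\mathcal S$ into $\sqrt{\epsilon/\beta}\,\mathcal S$. This proves part 3.

Finally, for a constant function, $H-\int_0^1d^*e^{-t\Delta}\,dt$ has a smooth kernel. Apply the construction above for $t\le1$, with $\epsilon=1$, $A=0$ and no $y$ variables. Positivity of $A$ was used only for large times. Nothing now depends on $\lambda$. The terms beyond $\mathcal U$ have coefficients $O(\beta^{1/2})$ and $O(\beta^{-1/2})\,dt=O(\tau)\,d\tau$, so they are principal as well. For large $L$, the Duhamel term is continuous. ∎

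## 5. Conclusion

Witten's products converge whether or not the gradient trees are transverse. The deformation itself selects a virtual count, and this count respects units, cyclic symmetry, commutativity and isometries. For a single tame Morse function, the limit is a finite dimensional model of the de Rham algebra that depends only on the function and the metric.

The theorem gives no rate of convergence, and it does not cover gradient fields that are merely smooth. Linearization enters through the local model of §4.2, and analyticity enters only through Lemma 9. We do not know whether every smooth Morse–Smale function has a limit in case (B).
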